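\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\Ev}{\mathbf E}
\newcommand{\Pv}{\mathbf P}
\newcommand{\Vv}{\mathbf{Var}}
\newcommand{\Cv}{\mathbf{Cov}}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\smallskip\noindent}

\begin{document}

\title{A power saving for the variance in planar growth models with general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the passage time over distance $n$ has variance at most of order
$n^{1-\ve}$, both in first-passage percolation on $\Zb^2$ and in the corner growth
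model. The weights are i.i.d.\ with an exponential moment, $\ve>0$ is an absolute
constant, and nothing is assumed about the limit shape. The same bound follows for the
current of the totally asymmetric exclusion process with general waiting times. The proof
shows that nearly linear variance would produce a Brownian passage time, and excludes
this by coupling it with its translates and reflections.
\end{abstract}

\section{Introduction}

First-passage percolation and the corner growth model describe a cluster that spreads
over the square lattice with independent random delays. The corner growth model is also
a description of the totally asymmetric exclusion process in which the waiting times for
jumps have an arbitrary distribution. Both models are expected to lie in the
Kardar--Parisi--Zhang class, where the time needed to cover distance $n$ has variance of
order $n^{2/3}$.

For exponential and geometric weights in the corner growth model, this scale was
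established by Johansson \cite{Jo} through exact formulas, and later by couplings in
\cite{BCS}. Bal\'azs and Sepp\"al\"ainen \cite{BS} found a coupling proof of the order
$t^{2/3}$ for the current variance of the asymmetric simple exclusion process, and their
method was extended to some zero range processes in \cite{BKoS}. They observe in \cite{BS}
that it is unclear which systems have these fluctuations. The coupling proofs rest on
explicit product invariant measures. When the law of the delays is changed, both these
measures and the exact formulas are lost. Finding arguments that do not depend on the law
is singled out as a major problem in \cite{Se}.

For general weights it has been difficult even to separate the fluctuation exponent from
the diffusive one. Kesten \cite{Ke93} bounded the first-passage variance by $Cn$.
Benjamini, Kalai and Schramm \cite{BKS} obtained $Cn/\log n$ for two-valued weights. This
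bound was extended to general weights in \cite{BR,DHS15}, and to certain last-passage
models in \cite{Gr}. It leaves the exponent equal to one; see \cite{ADH} for the history
of the problem. The closest earlier work is that of Basu, Sidoravicius and Sly
\cite{BSS1,BSS2}, who obtain $n^{1-\ve}$ for rotationally invariant first-passage models
in the plane. There the limit shape is a disk. On the lattice its curvature is unknown,
and it can have flat pieces.

In this paper we prove the bound $n^{1-\ve}$ on the lattice, for first- and last-passage
percolation and all weights with an exponential moment. To our knowledge this is the first
power saving for general i.i.d.\ lattice weights. It also brings the error in the
first-passage shape theorem below $n^{1/2}$, improving on \cite{Al,Te}. We do not reach
the conjectured $n^{2/3}$. Our $\ve$ comes from a compactness argument and is not explicit.

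The plan of gaining a constant factor per scale by resampling large regions is also that of
\cite{BSS2}. Our mechanism for the gain is different. Cut the plane into slabs, freeze the
weights outside one slab, and take the largest conditional variance that can result. By the
Efron--Stein inequality this quantity is subadditive in the width of the slab. If there is
no power saving, then at some scale the inequality is almost an equality. The passage time
is then almost a sum of independent contributions from thinner slabs, so it behaves like a
Brownian motion. (In the language of Tsirelson \cite{Ts}, it lies in the first chaos of the
noise.)

Such a Brownian passage time is very rigid. If two copies of it are positively correlated
in a slab, the van den Berg--Kesten inequality forces their geodesics to meet there.
Geodesics that meet twice coincide in between, and so the correlation in between is one.
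A planar crossing argument shows that the correlation with a translate is the same in three
separated slabs. A translate with correlation $1/2$ then gives a contradiction.

\smallskip
{\sl Notation.} We write $|x|$ for the $\ell^1$ norm and $\|\cdot\|_p$ for the $L^p$ norm.
Positive constants $c,C$ may change between occurrences. A quantity is \emph{negligible} if
it is $O(n^{-K})$ for every $K$. An event holds \emph{with high probability} if its
probability tends to one.

\section{The growth models and the results}

\head{The two models}
In \emph{first-passage percolation} (FPP) the edges of $\Zb^2$ carry i.i.d.\ weights
$t_e\ge0$. We assume
\begin{equation}\label{eq:fpp}
\Pv(t_e=0)<\tfrac12,\qquad \Ev e^{\lambda t_e}<\infty\ \text{ for some }\lambda>0.
\end{equation}
The passage time $T(x,y)$ is the least total weight of a path from $x$ to $y$. The limit
$\mu(z)=\lim_k \Ev T(0,kz)/k$ extends to a norm with the symmetries of the lattice.

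In the \emph{corner growth model}, or last-passage percolation (LPP), the sites carry
i.i.d.\ real weights $Y_x$ with
\begin{equation}\label{eq:lpp}
\Ev e^{\lambda|Y_x|}<\infty\ \text{ for some }\lambda>0.
\end{equation}
For $x\le y$, let $G(x,y)$ be the largest total weight of an up-right path from $x$ to $y$,
with the weight at $x$ omitted.

\head{Fluctuations of passage times and currents}
The main result bounds all centered moments.

\begin{tm}\label{tm:main}
There is an absolute constant $\ve\in(0,1/100]$ such that the following holds for every
$1\le p<\infty$.

{\rm(a)} Under \eqref{eq:fpp} there is a constant $C$ such that, for all $w\in\Zb^2$,
\[ \|T(0,w)-\Ev T(0,w)\|_p\le C|w|^{1/2-\ve}. \]

{\rm(b)} Under \eqref{eq:lpp}, for each $\kappa>0$ there is a constant $C$ such that,
whenever $\min(w_1,w_2)\ge\kappa|w|$,
\[ \|G(0,w)-\Ev G(0,w)\|_p\le C|w|^{1/2-\ve}. \]
The constants $C$ depend on $p$ and on the law of the weights. In particular both variances
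are at most $C|w|^{1-2\ve}$.
\end{tm}

A restriction on the direction is needed in (b), since along an axis $G$ is a sum of
i.i.d.\ variables. In FPP the mean can be replaced by the limiting norm.

\begin{cor}\label{cor:shape}
Under \eqref{eq:fpp}, $\|T(0,w)-\mu(w)\|_p\le C|w|^{1/2-\ve/8}$ for all $w\in\Zb^2$.
\end{cor}

Now suppose $Y_x\ge0$ and $\Ev Y_x>0$. Place particle $j\ge0$ at site $-j$ of $\Zb$. Let it
make its jump number $i\ge0$ to the right exactly $Y_{(i,j)}$ time units after it has
completed its earlier jumps and the target site has become vacant. Exponential weights give
the usual totally asymmetric simple exclusion process. Let $J(t)$ count the particles that
cross the bond $(0,1)$ by time $t$.

\begin{cor}\label{cor:current}
For any such waiting times satisfying \eqref{eq:lpp}, $\Vv(J(t))\le Ct^{1-2\ve}$ for $t\ge1$.
\end{cor}

\head{Results that we use}
Under \eqref{eq:fpp} there are constants $a_0,c,C>0$ such that the following hold. By
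\cite[Proposition 5.8]{Ke86},
\begin{equation}\label{eq:kesten}
\Pv\left(\begin{gathered}\text{some self-avoiding path from $0$ has}\\
\text{at least $k$ edges and weight below $a_0k$}\end{gathered}\right)\le Ce^{-ck}.
\end{equation}
By \cite{DHS14} and \cite{Al}, for $|z|\ge2$ and $u\ge0$,
\begin{gather}
\Pv\bigl(|T(0,z)-\Ev T(0,z)|\ge u|z|^{1/2}\bigr)\le Ce^{-cu},\label{eq:conc}\\
0\le\Ev T(0,z)-\mu(z)\le C|z|^{1/2}\log|z|.\label{eq:alex}
\end{gather}

For martingale differences $\Delta_i$, arbitrary nonnegative variables $Z_i$ and $p\ge2$,
we have \cite[Theorems 21.1 and 20.1]{Bu}
\begin{gather}
\Bigl\|\sum\Delta_i\Bigr\|_p\le C_p\Bigl\|\sum\Ev[\Delta_i^2|\Fc_{i-1}]\Bigr\|_{p/2}^{1/2}
 +C_p\bigl\|\max|\Delta_i|\bigr\|_p,\label{eq:burk}\\
\Bigl\|\sum\Ev[Z_i|\Fc_{i-1}]\Bigr\|_{p/2}\le C_p\Bigl\|\sum Z_i\Bigr\|_{p/2}.\label{eq:doob}
\end{gather}

Finally, let $A,A'$ be events determined by finitely many independent real variables. Let
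$A\,\square\,A'$ be the event that there are two disjoint sets of these variables whose
values force $A$ and $A'$ respectively. The van den Berg--Kesten (BK) inequality \cite{BK},
in the form given in \cite{AGH}, says that $\Pv(A\,\square\,A')\le\Pv(A)\Pv(A')$.

Section \ref{sc:reg} reduces Theorem \ref{tm:main} to a statement about bounded weights.
Section \ref{sc:br} constructs a Brownian passage time on the assumption that this statement
fails, and Section \ref{sc:no} derives the contradiction. The corollaries are proved last.

\section{Regular geodesics}\label{sc:reg}

\head{A common setting}
Fix $w$ with $w_1\ge w_2\ge0$, which is no loss by symmetry, and put
\[ n=|w|,\qquad b=(\log n)^4,\qquad \Lambda=[-n^2,n^2]^2. \]
A \emph{cell} is an edge in FPP and a site in LPP. An \emph{environment} $\om$ gives the
cells of $\Zb^2$ i.i.d.\ \emph{costs} in $[-b,b]$, nonnegative in FPP. It also gives them
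independent \emph{marks}, uniform on $(0,1)$, which only serve to break ties.

The allowed paths go from $0$ to $w$ inside $\Lambda$. They are self-avoiding in FPP and
up-right in LPP, where the initial site is not counted as a cell of the path. Let $F$ be the
least total cost of an allowed path. The \emph{geodesic} $\ga$ is the minimizer with the least
total mark, any remaining tie being broken by a fixed rule. We also regard $\ga$ as a
polygonal curve.

We use a \emph{time function} $\tau$ and a transversal vector $v$ with $\tau(v)=0$:
\[ \tau(x)=x_1,\ v=e_2\qquad\text{or}\qquad \tau(x)=x_1+x_2,\ v=e_1-e_2. \]
In LPP we always make the second choice. In both cases $n/2\le\tau(w)\le n$. The time of an
edge is the time of its midpoint. Call the environment \emph{regular} if:
\begin{itemize}
\item[(R1)] Exactly one allowed path minimizes (cost, mark) lexicographically.
\item[(R2)] If $x$ precedes $y$ on $\ga$, then $\ga$ takes at most
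$b\bigl(n^{0.6}+(\tau(y)-\tau(x))^+\bigr)$ steps from $x$ to $y$.
\item[(R3)] (LPP only.) The geodesic has no straight run of more than $n^{0.7}$ steps. Every
horizontal or vertical segment in $\Lambda$ with at most $n^{0.7}+1$ sites has total cost in
$[-n^{0.36},n^{0.36}]$.
\end{itemize}
By (R2), $\ga$ has at most $2bn$ steps and \emph{backtracks} by at most $bn^{0.6}$: its time
never falls by more than this amount.

We will repeatedly use the following \emph{exchange property}. Take two geodesics of regular
environments, either of which may have been translated or reflected through a point together
with its box and environment. Suppose they share vertices $x$ and $y$ other than their
endpoints, and the two environments agree on both portions between $x$ and $y$. Then these
portions are equal. Indeed, each portion has at most $2bn$ steps, so for large $n$ it lies in
both boxes. If they differed, we could substitute the lexicographically better one (either
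one, in case of a tie) for the other and erase loops. This contradicts (R1).

A choice of model, of $w$, of $\tau$ and of the cost distribution is called an
\emph{admissible problem} of size $n$ if
\begin{equation}\label{eq:adm}
\Pv(\om\text{ is not regular})\le\exp\{-(\log n)^3\}.
\end{equation}

\begin{pr}\label{pr:main}
There are absolute constants $\ve\in(0,1/100]$ and $n_0$, and constants $C_p$ depending only
on $p$, such that $\|F-\Ev F\|_p\le C_pn^{1/2-\ve}$ in every admissible problem of size
$n\ge n_0$.
\end{pr}

\head{Reduction of the theorem}
In FPP take the costs $t_e\wedge b$. In LPP truncate $Y_x$ to $[-b/2,b/2]$, subtract the mean
of the truncated variable, and change the sign. We may assume that $Y_x$ is not constant.

\begin{lm}\label{lm:adm}
Under the hypotheses of Theorem \ref{tm:main}, for all large $n$ these costs give an
admissible problem, for a suitable choice of $\tau$. Outside an event of negligible
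probability, $F$ equals $T(0,w)$ in FPP, and a deterministic constant minus $G(0,w)$ in LPP.
\end{lm}

\begin{proof}
Property (R1) holds almost surely. Outside an event of probability $Cn^4e^{-cb}$, no weight in
$\Lambda$ is changed by the truncation. The other events that we discard below have
probability at most $Ce^{-n^c}$.

{\sl First passage.} By \eqref{eq:kesten} we may assume that every self-avoiding path that
starts in $\Lambda$ and has $k\ge n^{0.6}$ edges has weight at least $a_0k$. By
\eqref{eq:conc} and \eqref{eq:alex}, for any fixed $C_0$ we may assume
\[ |T(x,y)-\mu(y-x)|\le n^{0.6}\qquad\text{for }|x|,|y|\le C_0n. \]
For $C_0$ large enough, every minimizing path for $T(0,w)$ then has at most $C_0n$ edges. So
$F=T(0,w)$, and $\ga$ is such a path.

Choose a linear function $\ell\le\mu$ with $\ell(w)=\mu(w)$. By the symmetries of $\mu$ we can
take $\ell_1\ge\ell_2\ge0$. These symmetries also give
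$\ell_1\|z\|_\infty\le\mu(e_1)\|z\|_\infty\le\mu(z)$. Set $\tau=x_1$ if $\ell_2\le\ell_1/2$,
and $\tau=x_1+x_2$ otherwise. In the second case write
$\ell(z)=\ell_2\tau(z)+(\ell_1-\ell_2)z_1$. In both cases
\begin{equation}\label{eq:ell}
\ell(z)\le C\tau(z)^++\mu(z)/2 .
\end{equation}
Let $x$ precede $y$ on $\ga$ and put $z=y-x$. Then
$\mu(x)+\mu(z)+\mu(w-y)\le\mu(w)+4n^{0.6}$, and hence $\mu(z)-\ell(z)\le4n^{0.6}$. By
\eqref{eq:ell}, $\mu(z)\le C(n^{0.6}+\tau(z)^+)$. The number of steps from $x$ to $y$ is at
most $n^{0.6}+T(x,y)/a_0$, which gives (R2).

{\sl Last passage.} Property (R2) is trivial, and the second part of (R3) follows from
Hoeffding's inequality. In the rest of this proof $G$ is computed from the truncated and
centered weights. Let $a(z)=\Ev G(0,z)$. This function is superadditive and vanishes on the
axes. The bounded differences inequality, applied to the antidiagonals, allows us to assume
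\[ |G(x,y)-a(y-x)|\le n^{0.55}\qquad\text{for }0\le x\le y\le w. \]
If $\ga$ contains a horizontal run of $r$ steps starting at $x$, then
\begin{equation}\label{eq:run}
a(w)\le a(x)+a(w-x-re_1)+4n^{0.55}\le a(w-re_1)+4n^{0.55}.
\end{equation}

We need two estimates on $a$. First, the two extreme paths to $he_1+e_2$ each have $h$ sites
of their own. The truncated weights have variances bounded below and fourth moments bounded
above, so $a(he_1+e_2)\ge c\sqrt h$.

Second, $a(z+e_2)\le a(z)+Cb$ if $|z|\le n$ and $z_2\ge\kappa n/2$. To see this, delete row
$j\in\{1,\dots,z_2\}$ and move the higher rows down. This preserves the law of the weights. If
the optimal path to $z+e_2$ has $L_j$ sites in row $j$, it yields a path to $z$ whose weight is
smaller by at most $2bL_j$. Take expectations and average over $j$, using $\sum_jL_j\le n+2$.

Now take $h=\lceil b^3\rceil$, $k=\lceil n^{0.6}\rceil$ and $r=kh\le n^{0.7}$. Then
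\[ a(w)\ge a(w-re_1-ke_2)+k\,a(he_1+e_2)\ge a(w-re_1)+k(c\sqrt h-Cb). \]
This contradicts \eqref{eq:run} for large $n$. Vertical runs are excluded in the same way.
\end{proof}

All moments of $T(0,w)$, $G(0,w)$ and $F$ are polynomially bounded in $n$. So Theorem
\ref{tm:main} follows from Lemma \ref{lm:adm} and Proposition \ref{pr:main}. In the next two
sections all problems are admissible, and constants do not depend on the problem.

\section{Nearly linear variance}\label{sc:br}

\head{Conditioning on the exterior of a slab}
Let $H=\lfloor\frac1{10}\log_2n\rfloor$. For $0\le j\le H$, divide $[0,\tau(w)]$ into $2^j$
half-open intervals of equal length. Extend the first to $-\infty$ and the last to $+\infty$.
The cells with time in one of these intervals form a \emph{slab of level $j$}. Before
extension every interval has length at least $n^{0.9}/2$.

An \emph{exterior condition} $\eta$ for a slab $S$ is an assignment of costs and marks to the
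cells outside $S$. Under $\Pv^\eta$ these are frozen and the cells in $S$ have their usual
law. If $S$ has level $j$, call $\eta$ \emph{good} when
\[ \Pv^\eta(\text{not regular})\le q_j:=\exp\{-(\log n)^3+j(\log n)^{3/2}\}. \]
Every $q_j$ is negligible. By \eqref{eq:adm} and Markov's inequality, each slab has good
exterior conditions. Define
\[ M_p(j)=\sup\bigl\{\|F-\Ev^\eta F\|_{L^p(\Pv^\eta)}:\ S\text{ of level }j,\
\eta\text{ good for }S\bigr\}. \]
In particular $M_p(0)=\|F-\Ev F\|_p$. Write $\Ev_{S'}$ for integration over the cells of $S'$
alone.

\begin{lm}\label{lm:rec}
Let $p\ge2$ and $0\le j\le j+k\le H$. Then
\begin{equation}\label{eq:crude}
M_p(j)\le C_pb^2(n2^{-j})^{1/2}.
\end{equation}
Suppose $\eta$ is good for a slab $S$ of level $j$, and $S'\subset S$ has level $j+k$. Up to
negligible errors,
\begin{align}
\|F-\Ev_{S'}F\|_{L^p(\Pv^\eta)}&\le M_p(j+k),\label{eq:infl}\\
M_p(j)&\le C_p\bigl(2^{k/2}M_2(j+k)+2^{k/p}M_p(j+k)\bigr).\label{eq:ros}
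\end{align}
\end{lm}

\begin{proof}
Work under $\Pv^\eta$ and reveal the cells $e$ of $S$ in $\Lambda$ one at a time. Let
$\Delta_e$ be the martingale differences of $F$, and let $\Fc_{e-}$ be the information
available before $e$ is revealed. Then $|\Delta_e|\le2b$. Resampling $e$ can increase $F$ only
if $e\in\ga$. By the symmetry between a cell and its resampled copy,
\[ \Ev[\Delta_e^2|\Fc_{e-}]\le4b^2\,\Pv(e\in\ga|\Fc_{e-}). \]
By (R2), $\ga$ has at most $Cbn2^{-j}$ cells in $S$, outside an event of negligible
probability. It always has at most $Cn^4$. Now \eqref{eq:burk} and \eqref{eq:doob} give
\eqref{eq:crude}.

Let $k\ge1$. The condition $\eta$ and the random cells of $S\setminus S'$ together form an
exterior condition for $S'$. By Markov's inequality it fails to be good with probability at
most $q_j/q_{j+k}$, which is negligible. Since $|F|\le Cbn^4$, we obtain \eqref{eq:infl}.

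Finally, reveal the $2^k$ subslabs $S_i$ of $S$ in order. The $i$th martingale difference is a
conditional expectation of $F-\Ev_{S_i}F$. Its $L^p$ norm is therefore bounded by
\eqref{eq:infl}. By the preceding paragraph its conditional variance is at most $M_2(j+k)^2$
plus a term of negligible $L^{p/2}$ norm. Apply \eqref{eq:burk}, bounding $\max|\Delta_i|^p$
by $\sum|\Delta_i|^p$.
\end{proof}

\head{Brownian sequences}
Consider a sequence of admissible problems for one of the two models, with sizes
$n\to\infty$. For each of them choose a slab $S$ of level at most $H$, a good exterior
condition $\eta$, and a number $s>0$. Dependence on $n$ is suppressed, and all limits are
along the sequence. With $\eta$ frozen, set
\[ X=(F-\Ev^\eta F)/s. \]
We view $X$ and $\ga$ as functions of a full environment $\om$, of which they use only the
cells in $S$.

Rescale time affinely so that the interval that defines $S$, before extension, becomes
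$[0,1]$. With high probability the environment is regular, and then $\ga$ backtracks by $o(1)$
in rescaled time. For a set $J$ of rescaled times let $\Gc_J$ be generated by the cells with
time in $J$, and put
\[ X_J=\Ev[X|\Gc_J]. \]
An interval is \emph{inner} if it has positive length and its closure lies in $(0,1)$. Let
$\theta_R$ denote translation by $Rv$. For a lattice symmetry $\sigma$ and a function $f$ of
the environment, write $f^\sigma(\om)=f(\om\circ\sigma)$.

We call the sequence \emph{Brownian} if there is a constant $C$ such that for every inner
interval $J$
\begin{gather}
\|X_J\|_2^2\to|J|,\qquad \bigl\|X-\Ev[X|\Gc_{J^c}]-X_J\bigr\|_2\to0,\label{eq:B1}\\
\limsup\|X_J\|_4\le C|J|^{1/2},\label{eq:B2}\\
\bigl\|X_J^{\theta_1}-X_J\bigr\|_2\to0.\label{eq:B3}
\end{gather}

\begin{pr}\label{pr:exist}
If Proposition \ref{pr:main} is false, then a Brownian sequence exists.
\end{pr}

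\begin{proof}
{\sl Step 1: choice of the scale.} Put
\[ \alpha_j=2^{j/2}M_2(j),\qquad\beta_j=2^{j/2}M_4(j),\qquad j_0=\lfloor H/2\rfloor. \]
For $p\ge4$, \eqref{eq:ros} and \eqref{eq:crude} give
\[ M_p(0)\le C_p\alpha_{j_0}+C_pb^2n^{1/2-1/80}. \]
So if Proposition \ref{pr:main} fails, there is a sequence of admissible problems with
$n\to\infty$ and $\alpha_{j_0}=n^{1/2-o(1)}$. By passing to a subsequence we keep the model
fixed. By \eqref{eq:crude} we can choose $\delta=\delta_n>0$, tending to zero, so that
\[ \alpha_j,\ \beta_j\le e^{\delta H/20}\alpha_{j_0}\qquad\text{for all }j\le H. \]
Let $j_*$ maximize $e^{-\delta j}\alpha_j$ over $j_0\le j\le H$. Then $j_*\le0.55H$ and
$\alpha_{j_*}\ge\alpha_{j_0}$, and
\begin{equation}\label{eq:alpha}
\alpha_{j_*+k}\le e^{\delta k}\alpha_{j_*}\qquad\text{for }0\le k\le H-j_*.
\end{equation}
By \eqref{eq:ros} with $p=4$, there is an absolute integer $k_0$ such that
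\[ \beta_j\le C\alpha_{j+k_0}+\tfrac12\beta_{j+k_0}+o(1). \]
Fix $k$ and iterate this $r=\lfloor0.4H/k_0\rfloor$ times, starting from $j=j_*+k$. The last
term is at most $2^{-r}e^{\delta H/20}\alpha_{j_*}=o(\alpha_{j_*})$. The others are summed with
the help of \eqref{eq:alpha}. Thus
\begin{equation}\label{eq:beta}
\limsup\beta_{j_*+k}/\alpha_{j_*}\le C,\qquad\text{with $C$ independent of $k$}.
\end{equation}
Set $s=M_2(j_*)$ and note that $s\ge n^{0.47}$ for large $n$. Choose a slab $S$ of level $j_*$
and a good $\eta$ so that $\Vv(X)\to1$.

{\sl Step 2: additivity.} Fix $k$, and let $S_1,\dots,S_{2^k}$ be the subslabs of $S$ of level
$j_*+k$. By \eqref{eq:infl}, \eqref{eq:alpha} and \eqref{eq:beta},
\begin{equation}\label{eq:infl2}
\|X-\Ev_{S_i}X\|_2^2\le2^{-k}+o(1),\qquad \|X-\Ev_{S_i}X\|_4\le C2^{-k/2}+o(1).
\end{equation}
Consider the Efron--Stein orthogonal decomposition \cite{ES} of $X$ with respect to these
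subslabs. For a nonempty set $U$ of indices, let $W_U$ be the squared norm of the component
indexed by $U$. Then
\[ \sum_UW_U\to1,\qquad \sum_{U\ni i}W_U=\|X-\Ev_{S_i}X\|_2^2\le2^{-k}+o(1). \]
Summing the second relation over $i$ shows that $\sum_{|U|\ge2}W_U\to0$. It follows that
$W_{\{i\}}\to2^{-k}$ for each $i$. Writing $X_i$ for the conditional expectation of $X$ given
the cells of $S_i$, we have
\[ \Bigl\|X-\sum_iX_i\Bigr\|_2\to0,\qquad\|X_i\|_2^2\to2^{-k}. \]

Let $J$ be inner. Both $f\mapsto\Ev[f|\Gc_J]$ and $f\mapsto f-\Ev[f|\Gc_{J^c}]$ are
contractions of $L^2$. They fix $X_i$ if $S_i$ lies inside $J$, and annihilate it if $S_i$ lies
outside $J$. At most two subslabs are of neither kind. Letting $n\to\infty$ and then
$k\to\infty$ gives \eqref{eq:B1}.

Next choose $k$ with $|J|\le2^{-k}<2|J|$. Two subslabs $S',S''$ cover $J$, and $X_J$ is a
conditional expectation of
\[ X-\Ev_{S'}\Ev_{S''}X=(X-\Ev_{S'}X)+\Ev_{S'}(X-\Ev_{S''}X). \]
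So \eqref{eq:B2} follows from \eqref{eq:infl2}.

{\sl Step 3: a unit translation.} Fix an inner $J$. Take integer times $A<A'$ whose rescaled
values lie in fixed inner intervals to the left and to the right of $J$. Let $D$ be the set of
cells with time in $(A,A']$. Define $\hat\om_e=\om_{e-v}$ for $e\in D$, and $\hat\om_e=\om_e$
otherwise. Then $\hat\om$ and $\om$ have the same law. We claim that for a suitable
deterministic choice of $A,A'$,
\begin{equation}\label{eq:shift}
\Ev^\eta\bigl(F(\hat\om)-F(\om)\bigr)^+\le Cn^{0.36}.
\end{equation}
The event that $\om$ is not regular makes a negligible contribution.

In FPP, translate by $v$ each portion of $\ga$ that lies in $D$. Reconnect each of its ends to
the rest of $\ga$ with at most two edges, and erase loops. The extra cost is at most $Cb$ times
the number of vertices of $\ga$ with time within $1$ of $A$ or $A'$. By (R2) and averaging, we
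can choose $A,A'$ so that the expectation of this number is at most $Cb$.

In LPP, change the first $e_2$ step of $\ga$ after time $A$ into an $e_1$ step. Change the last
$e_1$ step completed by time $A'+1$ into an $e_2$ step. Between these two steps the new path is
$\ga+v$, and elsewhere it is $\ga$. Its cost in $\hat\om$ differs from $F(\om)$ only through two
straight runs of $\ga$ and their translates by $-v$. By (R3) the difference is at most
$4n^{0.36}$. This proves \eqref{eq:shift}.

The variable $F(\hat\om)-F(\om)$ has mean zero, and $s\ge n^{0.47}$. Hence
$\|X(\hat\om)-X(\om)\|_1\to0$. Conditioning on $\Gc_J$ gives
$\|X_J^{\theta_{-1}}-X_J\|_1\to0$. Translation invariance and \eqref{eq:B2} now give
\eqref{eq:B3}.
\end{proof}

\section{There is no Brownian sequence}\label{sc:no}

Suppose that a Brownian sequence is given.

\head{Couplings}
A \emph{copy} of the sequence is its image under symmetries $\sigma=\sigma_n$ of one of two
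kinds. These are translations $\theta_{R_n}$, with arbitrary integers $R_n$, and reflections
$x\mapsto y_n-x$ for which the rescaled time of the center $y_n/2$ converges to some $m$. The
copy has passage time $X^\sigma$ and geodesic
\[ \ga^\sigma(\om)=\sigma\ga(\om\circ\sigma). \]
We keep the same rescaled time axis for all copies, and orient every geodesic from its earlier
endpoint to its later one. For a reflected copy the inner intervals are the images of the
original ones under $u\mapsto2m-u$.

By \eqref{eq:B1}, changing the endpoints of $J$ by $o(1)$ changes $X_J$ by $o(1)$ in $L^2$.
Thus every copy satisfies \eqref{eq:B1}--\eqref{eq:B3}. It also has the exchange property and
$o(1)$ backtracking with high probability.

Let $X,X'$ be two copies, with geodesics $\ga,\ga'$, and let $J$ be inner for both. We may
evaluate them in different environments $\om,\om'$. Say that they \emph{share} $J$ if $\om$ and
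$\om'$ agree on the cells with time in $J$, and these cells are independent of all remaining
cells of both environments. The \emph{trace} of a geodesic on $J$ is the set of its points with
time in $J$. Two geodesics \emph{meet in $J$} if their traces on $J$ intersect.

If $J$ is shared and is divided into $k$ equal intervals $J_r$, then orthogonality and
\eqref{eq:B1} give
\begin{equation}\label{eq:add}
(X_J,X'_J)=\sum_{r=1}^k(X_{J_r},X'_{J_r})+o(1)\qquad\text{in }L^2.
\end{equation}
The summands are independent and centered. By \eqref{eq:B2} their fourth moments are at most
$Ck^{-2}$ in the limit. Since $k$ is arbitrary, Lyapunov's theorem shows that every
subsequential limit in law of $(X_J,X'_J)$ is a centered Gaussian vector. Covariances converge
along with the laws, again by \eqref{eq:B2}.

The first lemma turns correlation into intersection.

\begin{lm}\label{lm:meet}
If two copies share $J$ and $\liminf\Cv(X_J,X'_J)>0$, then their geodesics meet in $J$ with
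high probability.
\end{lm}

\begin{proof}
Let $D$ be the event that they do not meet in $J$. Choose $\rho>0$ with
$\liminf\Cv(X_J,X'_J)\ge2\rho|J|$. Fix $k$ and $a>0$, and divide $J$ as in \eqref{eq:add}. Pass
to a subsequence along which $\Pv(D)$ tends to its upper limit and each pair
$(X_{J_r},X'_{J_r})$ converges in law. By \eqref{eq:add}, the set $\mathcal R$ of indices with
limiting correlation at least $\rho$ has at least $\rho k$ elements.

Put $u=a(|J|/k)^{1/2}$ and
\[ E_r=\{X_{J_r}\le-u,\ X'_{J_r}\le-u\}. \]
These events are independent. Let $\pi(a)$ be the probability that two standard normal
variables with correlation $\rho$ are both below $-a$. This probability increases with the
correlation, so $\lim\Pv(E_r)\ge\pi(a)$ for $r\in\mathcal R$.

Let $\mathcal H_r$ be generated by the cells of both environments with time outside $J_r$, and
define
\[ A_r=\{X\le\Ev[X|\mathcal H_r]-u\},\qquad A'_r=\{X'\le\Ev[X'|\mathcal H_r]-u\}. \]
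By \eqref{eq:B1}, $X-\Ev[X|\mathcal H_r]=X_{J_r}+o(1)$ in $L^2$. The variable $X_{J_r}$ is
independent of $\mathcal H_r$ and has a nondegenerate normal limit. The same holds for $X'$.
Consequently $A_r\cap A'_r$ differs from $E_r$ by an event of probability $o(1)$. Moreover
$\Pv(A_r|\mathcal H_r)$ and $\Pv(A'_r|\mathcal H_r)$ converge in probability to $\Phi(-a)$,
where $\Phi$ is the standard normal distribution function.

Condition on $\mathcal H_r$. If $A_r$ occurs, then the costs of the cells of $\ga$ with time in
$J_r$ force it, since they determine the cost of one allowed path. Likewise the cells of $\ga'$
force $A'_r$. On $D$ these two sets of cells are disjoint. The BK inequality gives
\[ \limsup\Pv(D\cap E_r)\le\Phi(-a)^2. \]
Let $Z=\sum_{r\in\mathcal R}\mathbf 1_{E_r}$, so that $\Vv(Z)\le\Ev Z$. By the inequalities of
Chebyshev and Markov,
\[ \Pv(D)\le\Pv\bigl(Z<\tfrac12\Ev Z\bigr)+\frac{2\,\Ev[Z;D]}{\Ev Z}
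\le\frac4{\rho k\,\pi(a)}+\frac{2\,\Phi(-a)^2}{\pi(a)}+o(1). \]
Let $k\to\infty$ and then $a\to\infty$. The bound tends to zero, because
$\log\pi(a)\sim-a^2/(1+\rho)$ while $\log\Phi(-a)^2\sim-a^2$.
\end{proof}

\begin{lm}\label{lm:local}
Let $J$ be inner, and let $K$ be a closed interval in the interior of $J$.

{\rm(a)} Suppose two copies share $J$, and $\|X_L-X'_L\|_2\to0$ for every interval
$L\subset J$. Then their geodesics have the same trace on $K$ with high probability.

{\rm(b)} With high probability, the trace on $K$ of the geodesic of any copy agrees with a
$\Gc_J$-measurable random set.
\end{lm}

\begin{proof}
Choose closed intervals in the interior of $J$ that are disjoint from $K$, one on each side of
it. By Lemma \ref{lm:meet} the geodesics meet in both with high probability. This gives two
common vertices $x,y$. Since backtracking is $o(1)$, the portions between $x$ and $y$ stay in
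$J$ and contain the entire traces on $K$. The exchange property proves (a).

For (b), apply (a) to one copy evaluated in two environments that agree on $J$ and are
independent elsewhere. By Fubini's theorem we can then fix the cells of the second environment
outside $J$.
\end{proof}

From now on the two copies are evaluated in the same environment. Part (b) has the following
consequence. Events determined by the traces of $(\ga,\ga')$ on two disjoint closed inner
intervals are asymptotically independent.

\begin{lm}\label{lm:twice}
Let $J_1,K,J_2$ be disjoint closed intervals, in this order, that are inner for two copies. If
\[ \liminf\Pv(\ga\text{ and }\ga'\text{ meet in }J_1\text{ and in }J_2)>0, \]
then $\|X_K-X'_K\|_2\to0$.
\end{lm}

\begin{proof}
Obtain $\om^*$ from $\om$ by resampling the cells with time in $K$. By Lemma \ref{lm:local}(b),
with high probability this changes neither geodesic in fixed neighborhoods of $J_1$ and $J_2$.
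So there is an event, with probability bounded away from zero, on which the four geodesics
\[ \ga(\om),\quad\ga'(\om),\quad\ga(\om^*),\quad\ga'(\om^*) \]
come from regular environments and have a common vertex $x$ near $J_1$ and a common vertex $y$
near $J_2$.

Work on this event. The portions of $\ga(\om)$ and $\ga(\om^*)$ before $x$ avoid $K$. Their
costs are unaffected by the resampling, so by optimality these costs are equal. The same is true
after $y$, and for $\ga'$. Between $x$ and $y$, the exchange property shows that
$\ga(\om)=\ga'(\om)$ and $\ga(\om^*)=\ga'(\om^*)$. Therefore
\[ X(\om^*)-X(\om)=X'(\om^*)-X'(\om) \]
with probability bounded away from zero.

Put $g=X_K-X'_K$. By \eqref{eq:B1} the difference of the two sides is $g(\om^*)-g(\om)+o(1)$ in
$L^2$. If $\|g\|_2^2$ had a positive subsequential limit, this difference would converge along
a further subsequence to a nondegenerate normal variable. The probability that it is zero would
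then tend to zero, a contradiction.
\end{proof}

\head{Reflections}
For an inner interval $K$ define
\[ c_K(R)=\Cv\bigl(X_K,X_K^{\theta_R}\bigr),\qquad R\in\Zb. \]
This is an even function of $R$. We now show that it is asymptotically the same for three
separated intervals. This is the only step of the present section that uses planarity.

\begin{lm}\label{lm:refl}
Let $K_1=[0.39,0.41]$, $K_2=[0.49,0.51]$ and $K_3=[0.59,0.61]$. Then for $i=1,3$,
\[ \sup_R|c_{K_i}(R)-c_{K_2}(R)|\to0. \]
\end{lm}

\begin{proof}
Take $m=0.45$ if $i=1$ and $m=0.55$ if $i=3$, so that $K_i=2m-K_2$. Choose $y_n\in\Zb^2$ such
that the rescaled time of $y_n/2$ tends to $m$. Consider the reflections
\[ \sigma_R(x)=y_n+Rv-x, \]
and write $\ga^R$ for the geodesic of the corresponding copy. Put
\[ J_1=[m-0.3,\,m-0.15],\qquad J_2=[m+0.14,\,m+0.31]. \]
These intervals are inner for both copies. Our aim is to choose $R$ so that $\ga$ and $\ga^R$
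meet in both of them.

Choose two lines $L_1,L_2$ on which $\tau$ is constant and belongs to $\frac12+\Zb$, with
rescaled times tending to $m-0.25$ and $m-0.2$. Order the points of each line in the direction
of $v$. Both geodesics cross each line an odd number of times. For $l=1,2$, let $z_l$ be the
highest point of $\ga^R$ on $L_l$. Let $Z_l(R)\in\{0,1\}$ be the parity of the number of points
of $\ga$ on $L_l$ strictly above $z_l$.

In the open strip between the times of the endpoints of $\ga$, this parity tells on which side
of $\ga$ a point lies. It is constant along any curve in the strip that avoids $\ga$. With high
probability the portion of $\ga^R$ between $z_1$ and $z_2$ stays in $J_1$. Hence, outside an
event of probability $o(1)$,
\begin{equation}\label{eq:cross}
Z_1(R)\ne Z_2(R)\quad\text{implies that $\ga$ and $\ga^R$ meet in }J_1.
\end{equation}

Let $p_l(R)=\Pv(Z_l(R)=1)$. The geodesics lie in finite boxes. So $p_l(R)=0$ for large positive
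$R$, and $p_l(R)=1$ for large negative $R$. By \eqref{eq:B3} and Lemma \ref{lm:local}(a), the
geodesics $\ga^R$ and $\ga^{R+1}$ have the same trace on $J_1$ with high probability. This is
uniform in $R$, because changing $R$ only translates the law of the pair. Thus
\[ \sup_R|p_l(R+1)-p_l(R)|\to0. \]
Let $R_n$ be the largest $R$ with $\max(p_1(R),p_2(R))\ge1/2$, and take $R=R_n$ from now on.
Then $\max(p_1,p_2)\to1/2$. The variables $Z_1,Z_2$ are asymptotically independent by Lemma
\ref{lm:local}(b), and so
\[ \Pv(Z_1\ne Z_2)=p_1(1-p_2)+p_2(1-p_1)+o(1)\to\tfrac12. \]
By \eqref{eq:cross} the geodesics meet in $J_1$ with probability at least $1/2-o(1)$.

The map $\sigma=\sigma_{R_n}$ is an involution. Replacing $\om$ by $\om\circ\sigma$ reflects the
two geodesics and interchanges them. The reflection of $J_1$ lies in $J_2$ for large $n$, so
they also meet in $J_2$ with probability at least $1/2-o(1)$. By asymptotic independence they
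meet in both intervals with probability at least $1/4-o(1)$.

Lemma \ref{lm:twice}, applied with $K=K_2$, now gives
\[ \bigl\|X_{K_2}-(X_{K_i})^\sigma\bigr\|_2\to0. \]
The law of the environment is invariant under $\sigma$ and under translations, and conjugation
by $\sigma$ reverses every translation. Since $c_{K_i}$ is even, the covariance of
$(X_{K_i})^\sigma$ with any of its translates is the corresponding value of $c_{K_i}$. The
Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\head{Proof of the theorem}
We have $c_{K_2}(0)\to|K_2|$. Since $X_{K_2}$ depends on finitely many cells, $c_{K_2}(R)=0$ for
large $R$. By \eqref{eq:B3},
\[ \sup_R|c_{K_2}(R+1)-c_{K_2}(R)|\to0. \]
So there are integers $R_n$ with $c_{K_2}(R_n)\to|K_2|/2$. Let $X'$ be the copy translated by
$R_nv$.

By Lemma \ref{lm:refl}, $c_{K_1}(R_n)$ and $c_{K_3}(R_n)$ have the same positive limit. By Lemma
\ref{lm:meet}, the geodesics of $X$ and $X'$ meet in $K_1$ and in $K_3$ with high probability.
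Lemma \ref{lm:twice} then gives $\|X_{K_2}-X'_{K_2}\|_2\to0$. But the choice of $R_n$ says that
\[ \|X_{K_2}-X'_{K_2}\|_2^2=2c_{K_2}(0)-2c_{K_2}(R_n)\to|K_2|>0. \]
Hence there is no Brownian sequence. Proposition \ref{pr:exist} now proves Proposition
\ref{pr:main}, and with it Theorem \ref{tm:main}. \qed

\smallskip
{\sl Remark.} The law of the costs was allowed to vary along the sequence in Proposition
\ref{pr:exist}. This is why $\ve$ does not depend on the weights. The norm $\mu$ entered only in
Lemma \ref{lm:adm}, to bound backtracking, and there only through its convexity and symmetry.

\section{Proofs of the corollaries}

\head{The limit shape}
We use a version of the convex hull argument of Alexander \cite{Al}. Write $a(z)=\Ev T(0,z)$.
For an integer $t\ge2$ define
\[ \mu_t(z)=\min\Bigl\{\sum_r\lambda_ra(u_r):\ z=\sum_r\lambda_ru_r,\ \lambda_r\ge0,\
u_r\in\Zb^2,\ |u_r|\le t\Bigr\}. \]
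This is a norm with $\mu\le\mu_t\le C|\cdot|$, and $\mu_t(z)\to\mu(z)$ as $t\to\infty$ for
$z\in\Zb^2$.

Let $t$ be large and $t<|z|\le t^2$. By \eqref{eq:kesten} and Theorem \ref{tm:main} with large
$p$, the following two statements hold with probability at least $1-C/t$. A minimizing path to
$z$ has at most $C|z|$ edges. For all $x,y$ within distance $Ct^2$ of the origin with
$|y-x|\le t$,
\[ T(x,y)\ge a(y-x)-t^{1/2-\ve/2}. \]
Cut the minimizing path into pieces of $t$ edges and take expectations. With
$d_t=Ct^{-1/2-\ve/2}$ this gives
\[ a(z)\ge(1-d_t)\mu_t(z). \]
The same inequality is trivial for $|z|\le t$. Hence $\mu_{t^2}\ge(1-d_t)\mu_t$. Iterating along
$t,t^2,t^4,\dots$, we obtain
\[ \mu_t(w)\le\mu(w)+C|w|\,t^{-1/2-\ve/2}. \]

The linear program that defines $\mu_t(w)$ has a minimizer with at most two nonzero
coefficients. Replace them by their integer parts. The remainder $z^*$ is a lattice point with
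$|z^*|\le2t$. Subadditivity, the inequality $\mu\le a$, and \eqref{eq:alex} applied to $z^*$
give
\[ a(w)\le\mu_t(w)+Ct^{1/2}\log t. \]
The choice $t=\lceil|w|^{1-\ve/2}\rceil$ yields $0\le a(w)-\mu(w)\le C|w|^{1/2-\ve/8}$.
Together with Theorem \ref{tm:main}(a), this proves Corollary \ref{cor:shape}. \qed

\head{The current}
Particle $j$ crosses the bond $(0,1)$ at time $D_j=Y_0+G(0,(j,j))$. Thus $J(t)>j$ if and only if
$D_j\le t$. Superadditivity gives $\Ev D_{j+1}-\Ev D_j\ge2\Ev Y_0$. Let $j(t)$ be the first $j$
with $\Ev D_j>t$, so that $j(t)\le Ct$.

Let $u\ge1$ be an integer. If $|J(t)-j(t)|>u$, then one of $D_{j(t)+u}$ and $D_{j(t)-1-u}$
differs from its mean by at least $2u\,\Ev Y_0$. The second possibility arises only when its
index is nonnegative. By Theorem \ref{tm:main}(b),
\[ \Pv\bigl(|J(t)-j(t)|>u\bigr)\le C\bigl((t+u)^{1/2-\ve}/u\bigr)^p. \]
Take $p=6$, multiply by $u$, and sum over $u\ge t^{1/2-\ve}$. This gives
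$\Ev(J(t)-j(t))^2\le Ct^{1-2\ve}$ and proves Corollary \ref{cor:current}. \qed

\end{document}
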